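\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\ran}{range}
\DeclareMathOperator{\tr}{tr}

\title[Iterative thresholding for gapless spin chains]{Iterative thresholding for the low-energy spectrum\\ of gapless spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

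\begin{abstract}
We show that the bottom of the spectrum of a nearest-neighbour chain of $n$ spins can be computed at a cost polynomial in the number of low-lying states, without any spectral gap. If at most $N$ eigenvalues lie within $\eta$ of the ground energy, then those within $\eta/2$ are obtained to accuracy $\eps$, together with matrix product states, in $\exp(O(\eta^{-1}\log^2(2/\eta)))\,(nN/\eps)^{O(1)}$ operations. For chains with a low density of states, this replaces the $n^{O(\log n)}$ bound of Arad, Landau, Vazirani and Vidick by a polynomial. For chains with the thermodynamics of a conformal critical point, the cost is $\exp(O(n^{1/3}\log^2 n))$. The method combines unbiased sampling of subspaces with soft thresholding of iterates.
\end{abstract}

\maketitle

\section{Introduction}

The state space of a chain of $n$ quantum spins has dimension exponential in $n$. Its low-energy states are nevertheless routinely computed, by working with low-rank tensor representations known as matrix product states or tensor trains \cite{White,Oseledets}. We consider Hamiltonians
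\begin{equation}\label{eq:H}
 H=h_1+\dots+h_{n-1}\quad\text{on }(\C^d)^{\otimes n},\qquad 0\le h_i\le I,
\end{equation}
where $h_i$ acts on the sites $i$ and $i+1$, and $d\ge2$ is fixed. Interactions of finite range reduce to this form by grouping sites and rescaling. Let $E_0\le E_1\le\dots$ be the eigenvalues of $H$, with orthonormal eigenvectors $\psi_0,\psi_1,\dots$

Some assumption on $H$ is needed for an efficient method, since approximating $E_0$ is QMA-hard \cite{AGIK}. When $E_1-E_0$ is bounded below by a constant, the ground state can be computed in polynomial time \cite{LVV,Huang}. Much less is known once the gap closes. Arad, Landau, Vazirani and Vidick \cite{ALVV} considered gapless chains with a \emph{low density of states}, meaning that an energy window of constant width above $E_0$ contains only polynomially many eigenvalues. They computed the low-lying states of such chains in time $n^{O(\log n)}$. To our knowledge, it has remained open whether polynomial time is enough.

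We prove that it is. This follows from a bound that holds for every chain and every window, and that is still subexponential for critical chains, where the density of states is not low.

\subsection{Rationale and main result}

Fix $\vartheta\in(0,1)$. Let $0<\eta\le1$, and let $N$ be a known bound
\begin{equation}\label{eq:N}
 \#\{i: E_i\le E_0+\eta\}\le N .
\end{equation}
Our main result, Theorem~\ref{thm:main}, is a randomized method that finds all $E_i\le E_0+\vartheta\eta$ up to an error $\eps$, with orthonormal matrix product states attaining these values, in
\begin{equation}\label{eq:cost}
 \exp\bigl(C\eta^{-1}\log^2(2/\eta)\bigr)\,(nN/\eps)^{C}
\end{equation}
operations. Here $C$ depends only on $d$ and $\vartheta$. No gap, frustration-freeness or initial guess is assumed.

The method sweeps through the chain. At position $c$ it holds a subspace $S$ of the first $c$ sites that nearly supports the wanted eigenvectors. Write $e^{O(L)}$ for the budget \eqref{eq:cost}. Each step rests on three observations.

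First, the dimension of $S$ can be reduced by a random projection that is \emph{unbiased}. The resulting noise has large norm. However, if $q$ directions are kept, its component in the $N$-dimensional low-energy space has mean square only $O(N/q)$. The rest of the noise can be removed by a spectral filter. Low-energy errors thus never need to be contracted, which is what would require a gap. They merely add up over the sweep.

Second, there is a filter that damps energies above $E_0+\eta$ by $e^{-L}$ and has at most $e^L$ terms across the current cut. Its left factors are explicit products of Richardson steps $I-\delta(H_j-\sigma)$ for the first $j$ sites, interrupted by a few single-site operators.

Third, this expansion is badly conditioned. Its factors have to be applied with accuracy $\exp(-\Theta(\eta^{-1}L\log L))$, so any method whose ranks are polynomial in the inverse accuracy exceeds the budget. Here we use the idea of Bachmayr, Dolbeault and Sachsenmaier \cite{BDS}, which builds on \cite{BS}. Soft thresholding of singular values is non-expansive, so it can be applied after every step of an iteration. If the threshold is tied to the error, all iterates have ranks comparable to the \emph{best} approximation ranks at that error. We show that these best ranks are $e^{O(L)}$, even at the accuracy required.

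For constant $\eta$ and polynomial $N$, the cost \eqref{eq:cost} is polynomial. If instead
\[
 \log\tr e^{-\beta(H-E_0)}=O(n/\beta)\quad\text{at }\beta=n^{2/3},
\]
as conformal field theory predicts for critical chains \cite{Affleck}, the cost is $\exp(O(n^{1/3}\log^2n))\,\eps^{-C}$. The same tools also give a result with no hypothesis on the spectrum: for every chain, $E_0$ can be found up to a constant additive error in $\exp(O(n^{2/3}\log n))$ operations.

Throughout, costs are counts of arithmetic operations. An eigenvalue or singular value decomposition of a $p\times p$ matrix is taken to be exact and is counted as $O(p^3)$ operations. We do not analyze rounding errors.

\subsection{Novelty and relation to previous work}

Sweeping with subspaces that nearly support the ground state, called viable sets, is due to Landau, Vazirani and Vidick \cite{LVV}. It was extended in \cite{Huang,CF}. The closest earlier work is \cite{ALVV}, from which we take the cycle of random projection, filtering and joint trimming of a basis. That paper also proves the existence of succinct representations when the density of states is low; earlier entanglement bounds from densities of states are in \cite{Hastings,Masanes}. In \cite{ALVV}, a random projection is used to retain some overlap, which the filter then amplifies. Without a gap, each of the $\log n$ rounds uses up part of the energy window. In our analysis one window serves for all steps. Unbiased compression inside a power method is familiar from \cite{LW}, and the variance calculation is that of \cite{Hutchinson}.

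The device of looking at many neighbouring cuts, one of which is crossed only rarely, comes from Arad, Kitaev, Landau and Vazirani \cite{AKLV}. Related rank estimates for imaginary-time evolution are given in \cite{KAA}. We use a complex-analytic form of this device. It applies to exact functions of $H$, so that no spectral truncation of the Hamiltonian is needed, and it produces left factors that can be applied by thresholded iteration.

The thresholding estimates in Section~\ref{sec:thresholding} adapt those of \cite{BS,BDS}, which concern operator equations and time integration. A priori bounds for truncated many-body iterations were also obtained in \cite{Kim,CWZ}. The costs there are polynomial in the inverse accuracy, which would not suffice here.

We are not aware of an earlier subexponential bound for general chains with critical thermodynamics. The dependence of \eqref{eq:cost} on $1/\eta$ is unlikely to be polynomial: for $N=1$ and inverse polynomial $\eta$, finding the ground state is at least as hard as factoring \cite{SCV}.

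\subsection{Outline}

Section~\ref{sec:filter} constructs the filter and its expansion. Section~\ref{sec:thresholding} describes the rank reduction and the algorithm, which is analyzed in Section~\ref{sec:analysis}. Section~\ref{sec:general} treats chains without a bound on the density of states. Auxiliary results are proved in the appendix.

\section{Low-rank spectral filters}\label{sec:filter}

\subsection{Notation}

Let $\cH_c=(\C^d)^{\otimes c}$ be the space of the first $c$ sites, with $\cH_0=\C$, and let $\cH_{>c}$ be that of the remaining sites. The \emph{rank at the cut $c$} of a vector is its rank as an element of $\cH_c\otimes\cH_{>c}$. For operators, the analogous quantity is called the Kronecker rank. Vectors are stored as tensor trains. Sums, inner products, products with operators in the same format, and singular value decompositions at a cut then have costs polynomial in $n$, the ranks and the mode sizes \cite{Oseledets}. The letter $C$ denotes constants depending only on $d$ and $\vartheta$.

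Let $H_j=h_1+\dots+h_{j-1}$, with $H_0=H_1=0$, and let $\lambda_j$ be its least eigenvalue. Positivity of the $h_i$ and product trial states give, for $c\le j<m$,
\begin{equation}\label{eq:lambda}
 0\le\lambda_c\le\lambda_j\le\lambda_c+j-c,\qquad h_{j+1}+\dots+h_{m-1}\ge\lambda_m-\lambda_j-1 .
\end{equation}
We work with the Richardson operators
\[
 B_j(\delta,\sigma)=I-\delta(H_j-\sigma).
\]
Their Kronecker ranks are at most $d^2+2$. If $0\le\sigma\le\lambda_j$ and $0<\delta\le1/n$, then $0\le B_j(\delta,\sigma)\le I$.

We also use the following fact. Let $v$ be a unit vector at distance $\rho<1$ from a subspace, and let $\phi$ be its normalized projection onto that subspace. Since $\phi\phi^*-vv^*$ has nonzero eigenvalues $\pm\rho$,
\begin{equation}\label{eq:rayleigh}
 |\langle\phi,G\phi\rangle-\langle v,Gv\rangle|\le n\rho\qquad\text{whenever }0\le G\le nI .
\end{equation}

\subsection{The filter}

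The parameter $\ell$ in the next lemma trades the length $T$ of the iteration against the size of the coefficients. The proof is given in the appendix.

\begin{lemma}\label{lem:filter}
There is $C_0\ge1$, depending only on $\vartheta$, with the following property. Let $3\le\ell\le n$, $L\ge1$, $0<\eta\le1$ and $0\le\sigma\le E_0$. Put $\delta=1/(4n)$ and $T=C_0L/\sqrt{\eta\ell}$. Then there is an operator
\[
 K=\sum_{0\le a\le T/\delta}\kappa_aB_n(\delta,\sigma)^a,\qquad \sum_a|\kappa_a|\le e^{4T\ell},\qquad 0\le K\le I,
\]
whose eigenvalue on $\psi_i$ is at least $1-e^{-L}$ if $E_i\le\sigma+\vartheta\eta$, and at most $e^{-L}$ if $E_i\ge\sigma+\eta$.
\end{lemma}

\subsection{Separation across a window of cuts}

For an integer $p\ge1$, define the set of exponents
\[
 \cT_p=\{u2^v: u,v\in\mathbb{Z},\ 0\le u\le4p^2,\ v\ge0\}.
\]
Let $c\ge0$ and $\ell\ge1$ be integers with $c+\ell<n$. Let $0<\delta\le1/(2n)$ and $T\ge1$, and let $k\ge(16+2d^2)T$ be an integer. In particular $k\ge24T$. We call a shift $\sigma'$ \emph{admissible} if
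\[
 \max\{0,\lambda_c-2\}\le\sigma'\le\lambda_c .
\]
For $c<j\le c+\ell$, let $\cW_j$ be the set of \emph{words}
\begin{equation}\label{eq:word}
 w=B'^{\,t_0}X_1B'^{\,t_1}\cdots X_iB'^{\,t_i},\qquad B'=B_j(2\delta,\sigma'),
\end{equation}
where $0\le i\le k$, each $X_\nu$ is one of the $d^2$ matrix units at site $j$, and the $t_\nu\in\cT_{3k\ell}$ have sum at most $2T/\delta$. There are at most $(36k^2\ell^2+1)(1+\log_2(2T/\delta))$ choices for each exponent. Hence
\begin{equation}\label{eq:W}
 |\cW_j|\le W:=\bigl(k\ell\log(T/\delta)\bigr)^{Ck}.
\end{equation}

\begin{prop}\label{prop:sep}
Let $c+\ell<m\le n$ and $0\le\sigma\le\lambda_m$, and let $\sigma'$ be admissible. Consider
\[
 \Omega=Y_0BY_1B\cdots BY_a,\qquad B=B_m(\delta,\sigma),\qquad a\le T/\delta,
\]
where the $Y_\nu$ are operators of norm at most one on the sites $c+\ell+1,\dots,m$. Then there are operators $Z_{j,w}$ on the sites $j+1,\dots,m$ such that
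\[
 \Bigl\|\Omega-\sum_{j=c+1}^{c+\ell}\sum_{w\in\cW_j}w\otimes Z_{j,w}\Bigr\|\le e^{-k\ell/2},\qquad \sum_{j,w}\|Z_{j,w}\|\le e^{2k\ell}.
\]
\end{prop}

\begin{proof}
Let $J=\{c+1,\dots,c+\ell\}$. For $z\in\C^J$, define $\Omega(z)$ by replacing $h_i$ with $z_ih_i$, for $i\in J$, in every factor $B$. This is a polynomial in $z$, equal to $\Omega$ at $z=(1,\dots,1)$. If all $|z_i|\le3$, each modified factor has norm at most $1+4\delta\ell$, so that $\|\Omega(z)\|\le e^{4T\ell}$.

Let $\Pi_i$ delete the monomials of degree greater than $k$ in $z_i$. For a polynomial $f$ in the variable $z_i$,
\[
 \bigl((I-\Pi_i)f\bigr)(1)=\frac1{2\pi\mathrm{i}}\oint_{|z_i|=3}\frac{f(z_i)}{z_i^{k+1}(z_i-1)}\,dz_i ,
\]
which is an integral against a complex measure of total variation at most $3^{-k}$. We apply the identity
\begin{equation}\label{eq:telescope}
 I=\prod_{i\in J}(I-\Pi_i)+\sum_{j\in J}\Pi_j\prod_{i\in J,\ i>j}(I-\Pi_i)
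\end{equation}
to $\Omega(z)$ and evaluate at $(1,\dots,1)$. The first term has norm at most $3^{-k\ell}e^{4T\ell}\le e^{-3k\ell/4}$.

Now fix $j\in J$. The corresponding term is an integral of $(\Pi_j\Omega)(z)$, against a measure of total variation at most one, over points with $z_i=1$ for $i\le j$ and $|z_i|=3$ for $i>j$. Keeping $z_j$ free for the moment, each modified factor $B$ equals
\[
 \tfrac12B'+\tfrac12B''-\delta z_jh_j,\qquad B''=I-2\delta\Bigl(\sum_{j<i<m}z_ih_i+\sigma'-\sigma\Bigr),
\]
with $z_i=1$ for $i\notin J$. Here $0\le B'\le I$ acts on the first $j$ sites, and $B''$ acts on the others. By \eqref{eq:lambda} and admissibility, the spectrum of $\sum_{j<i<m}h_i+\sigma'-\sigma$ lies in $[-\ell-3,n]$. Therefore
\[
 \|B''\|\le1+2\delta(\ell+3+4\ell)\le1+16\delta\ell .
\]

Write $h_j=\sum_XX\otimes h_X$, where $X$ runs over the matrix units at site $j$ and $\|h_X\|\le1$, and multiply out the product $\Omega(z)$. The operators $B''$, $h_X$ and $Y_\nu$ all act to the right of the cut $j$. Each term is thus of the form
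\[
 z_j^{\,i}\,B'^{\,a_0}X_1B'^{\,a_1}\cdots X_iB'^{\,a_i}\otimes Z,\qquad a_0+\dots+a_i\le a,
\]
and $\Pi_j$ keeps the terms with $i\le k$. With scalar factors absorbed into the operators $Z$, their norms sum to at most
\[
 (1+8\delta\ell+\delta d^2)^a\le e^{(8+d^2)T\ell}\le e^{k\ell/2}.
\]

By Lemma~\ref{lem:nodes} with $p=3k\ell$, each $B'^{\,a_\nu}$ is within $2\cdot3^{-p}$ of a combination of powers $B'^{\,t}$ with $t\in\cT_p$ and $t\le2a_\nu$, whose coefficients have absolute sum at most $2$. These substitutions turn each left factor into a combination of words, with absolute coefficient sum at most $2^{k+1}$. They change it by at most $(1+2\cdot3^{-p})^{k+1}-1\le4(k+1)3^{-p}$ in norm. We integrate over $z$ and sum over $j$. Since $k\ell\ge24$, the total error is at most
\[
 e^{-3k\ell/4}+4\ell(k+1)3^{-3k\ell}e^{k\ell/2}\le e^{-k\ell/2},
\]
and $\sum\|Z_{j,w}\|\le\ell2^{k+1}e^{k\ell/2}\le e^{2k\ell}$.
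\end{proof}

The order of the factors in \eqref{eq:telescope} matters. It confines the complex couplings to the right factors, which the algorithm never computes. The proposition also bounds the ranks of the words themselves.

\begin{cor}\label{cor:rank}
Let $\ell,\delta,T,k$ be as above, $m\le n$ and $0\le\sigma\le\lambda_m$. Let $\Omega$ be a product as in Proposition~\ref{prop:sep} in which all $Y_\nu$ act on site $m$. Then at every cut, $\Omega$ is within $e^{-k\ell/2}$ of an operator of Kronecker rank at most $\ell d^{2\ell}W$.
\end{cor}

\begin{proof}
At a cut $c'<\ell$, every operator has Kronecker rank at most $d^{2\ell}$. For $\ell\le c'<m$, apply Proposition~\ref{prop:sep} with $c=c'-\ell$ and $\sigma'=\lambda_c$. Each $w\otimes Z_{j,w}$ has Kronecker rank at most $d^{2(c'-j)}\le d^{2\ell}$ at the cut $c'$.
\end{proof}

\section{Thresholding strategy and resulting algorithm}\label{sec:thresholding}

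\subsection{Rank reduction}

If $u=\sum_\nu s_\nu\,a_\nu\otimes b_\nu$ is a singular value decomposition at the cut $c$, soft thresholding with parameter $\alpha>0$ is defined by
\[
 \cS^c_\alpha u=\sum_\nu\max\{s_\nu-\alpha,0\}\,a_\nu\otimes b_\nu .
\]
This is the proximal map of $\alpha$ times the nuclear norm, and hence non-expansive: $\|\cS^c_\alpha u-\cS^c_\alpha v\|\le\|u-v\|$, see \cite{BS,BDS}. Moreover,
\begin{equation}\label{eq:F}
 \cS_\alpha^cu=(F\otimes I)u=(I\otimes F')u
\end{equation}
with operators $0\le F,F'\le I$ depending on $u$. Thus $\cS^c_\alpha$ does not increase the rank at any other cut. As in \cite{BS}, we write $\cS_\alpha$ for the composition of these maps over all cuts between sites, taken from left to right.

\subsection{Thresholded products}

The next lemma is the form in which we use the argument of \cite{BS,BDS}. Its rank bound depends on the accuracy $\zeta$ only through the approximation rank $r$.

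\begin{lemma}\label{lem:thresh}
Let $\Phi_1,\dots,\Phi_t$ be operators of norm at most one on $\cH_m$, $m\le n$, and let $x^i=\Phi_i\cdots\Phi_1x^0$. Assume that at every cut, each $x^i$ is within $\zeta$ of a vector of rank at most $r$. Set
\begin{equation}\label{eq:iteration}
 u^0=x^0,\qquad u^i=\cS_\alpha(\Phi_iu^{i-1}),\qquad\alpha=\zeta/\sqrt r .
\end{equation}
Then $\|u^i-x^i\|\le2in\zeta$, and all ranks of $u^1,\dots,u^t$ are at most $10t^2n^2r$.
\end{lemma}

\begin{proof}
The singular values of $x^i$ at a cut $c$ satisfy
\[
 \|x^i-\cS^c_\alpha x^i\|^2=\sum_\nu\min\{s_\nu,\alpha\}^2\le r\alpha^2+\zeta^2=2\zeta^2 .
\]
By non-expansiveness, $\|\cS^c_\alpha u-x^i\|\le\|u-x^i\|+2\zeta$ for every $u$. Since the $\Phi_i$ do not increase errors, the error bound follows by induction.

In particular, each vector $u$ to which some $\cS^c_\alpha$ is applied lies within $2tn\zeta+\zeta\le3tn\zeta$ of a vector of rank $r$ at the cut $c$. So $u$ has at most $r+(3tn\zeta/\alpha)^2\le10t^2n^2r$ singular values above $\alpha$. By \eqref{eq:F}, thresholding at the later cuts preserves this bound.
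\end{proof}

\subsection{The sweep}

With constants $A$ and $C_1$ to be fixed, let
\[
 L\ge L_0:=C_1\bigl(\log(nN)+\eta^{-1}\log^2(2/\eta)\bigr),
\]
and choose
\begin{equation}\label{eq:param}
 \ell=\Bigl\lceil\frac{A\log^2L}{\eta}\Bigr\rceil,\quad\delta=\frac1{4n},\quad T=\frac{C_0L}{\sqrt{\eta\ell}},\quad k=\lceil(16+2d^2)T\rceil,\quad q=\lceil e^L\rceil .
\end{equation}

\begin{lemma}\label{lem:param}
If $A$, and then $C_1$, are large enough in terms of $d$ and $\vartheta$, then for all $L\ge L_0$,
\[
 3\le\ell\le L,\quad T\ge1,\quad k\ell\ge24L,\quad k\log L\le L,\quad\ell d^\ell\le e^{L/2},\quad W\le e^{L/2}.
\]
\end{lemma}

\begin{proof}
The function $L/\log^2L$ increases for $L\ge e^2$. Evaluating it at $C_1\eta^{-1}\log^2(2/\eta)$ shows that $L/\log^2L\ge\eta^{-1}C_1/(2\log C_1+3)^2$. For given $A$, we can therefore make $\ell/L$ as small as we like by increasing $C_1$. This gives the bounds on $\ell$ and $\ell d^\ell$, and then $T\ge\sqrt L\ge1$. Also $k\ell\ge24T\ell\ge24L$.

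Next, $k\le CT\le CL/(\sqrt A\log L)$ with $C$ independent of $A$. For large $A$ this gives $k\log L\le L$, and hence $\log(T/\delta)\le\log(4nL)\le L$. By \eqref{eq:W}, $\log W\le Ck\log L\le CL/\sqrt A$, which is at most $L/2$ for large $A$.
\end{proof}

Below we enlarge $C_1$ without comment, so that fixed polynomials in $n$, $N$ and $L$ are bounded by $e^{L/12}$. A subspace $S\subset\cH_c$ is stored through an isometry $X$ onto it, written as a tensor train with the column index as an additional last mode. By the ranks of $S$ we mean those of $X$ at the cuts between sites. Linear combinations of columns, and in particular orthonormalization, do not increase them.

\medskip
\noindent\textbf{Algorithm 1.} Set $L=L_0+4\log(1/\eps)$, $c=0$ and $S=\C$. While $c+\ell<n$, perform the following steps.
\begin{enumerate}
\item \emph{Shift.} Compute the least eigenvalue $\mu$ of $X^*H_cX$, where $X$ is an isometry onto $S$. Put $\sigma'=\max\{0,\mu-2\}$.
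\item \emph{Sampling.} Draw a $(\dim S)\times q$ matrix $R$ with independent entries $\pm q^{-1/2}$ of uniform sign. Put $S'=\ran(XR)$.
\item \emph{Thresholded products.} Let $c<j\le c+\ell$ and $w\in\cW_j$. For each $x$ in a product orthonormal basis of $S'\otimes(\C^d)^{\otimes(j-c)}$, compute an approximation $\tilde wx$ of $wx$ by \eqref{eq:iteration}, one factor of $w$ at a time. Use $\zeta=e^{-5k\ell}$ and the value $r$ from Lemma~\ref{lem:words}. Extend $\tilde w$ linearly.
\item \emph{Extension.} Put $S^+=\sum_{j,w}\ran(\tilde w)\otimes(\C^d)^{\otimes(c+\ell-j)}\subset\cH_{c+\ell}$.
\item \emph{Trimming.} With an isometry $X^+$ onto $S^+$ and $\alpha=e^{-7L}$, replace $S$ by $\ran(\cS_\alpha X^+)$ and $c$ by $c+\ell$.
\end{enumerate}
Return the Ritz values $\mu_0\le\mu_1\le\dots$ and orthonormal Ritz vectors $\phi_0,\phi_1,\dots$ of $H$ in $S\otimes\cH_{>c}$. The run is stopped as a failure if $S=\{0\}$, or if a rank in step 3 exceeds the bound of Lemma~\ref{lem:thresh}.

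\section{Analysis of the sweep}\label{sec:analysis}

We call $\psi_i$ a \emph{target} if $E_i\le E_0+\vartheta\eta$. For a subspace $S\subset\cH_c$, we set
\[
 \err(S)=\max_{\psi\text{ target}}\dist(\psi,S\otimes\cH_{>c}).
\]
The statements of Sections~\ref{sec:acc} and~\ref{sec:ranks} hold for every $L\ge L_0$.

\subsection{Local accuracy bound}\label{sec:acc}

The error $\err(S)$ enters the following estimate with constant one. This is what allows us to do without a gap.

\begin{prop}\label{prop:local}
Let $c+\ell<n$ and $\dim S\le e^Lq$, and let $\sigma'$ be admissible. Assume that, for every outcome of step 2, the vectors in step 3 satisfy $\|\tilde wx-wx\|\le e^{-4k\ell}$. Then $\dim S^+\le e^Lq$, and with probability at least $1-1/(10n)$,
\[
 \err(S^+)\le\err(S)+e^{-L/3}.
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:param}, $\dim S^+\le\ell d^\ell Wq\le e^Lq$.

Let $K$ be the filter of Lemma~\ref{lem:filter} with $\sigma=E_0$. We apply Proposition~\ref{prop:sep} to each of its powers, with $m=n$ and $Y_\nu=I$. As $4T\le k/6$, this gives
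\[
 \Bigl\|K-\sum_{j,w}w\otimes Z_{j,w}\Bigr\|\le e^{-k\ell/3}\le e^{-L},\qquad\sum_{j,w}\|Z_{j,w}\|\le e^{3k\ell}.
\]
On the domain of $\tilde w$, the operator norm of $\tilde w-w$ is at most $(qd^\ell)^{1/2}e^{-4k\ell}\le e^{-L-3k\ell}$. For $v\in S'\otimes\cH_{>c}$, the vector $\sum(\tilde w\otimes Z_{j,w})v$ belongs to $S^+\otimes\cH_{>c+\ell}$. Hence
\begin{equation}\label{eq:Kv}
 \dist(Kv,S^+\otimes\cH_{>c+\ell})\le2e^{-L}\|v\|\qquad\text{for all }v\in S'\otimes\cH_{>c}.
\end{equation}

For a target $\psi$, consider
\[
 v=(XRR^{\mathsf T}X^*\otimes I)\psi\in S'\otimes\cH_{>c},\qquad \xi=v-(XX^*\otimes I)\psi .
\]
Let $P$ be the spectral projection of $H$ for $[E_0,E_0+\eta]$, which has rank at most $N$. Lemma~\ref{lem:variance}, applied to each vector of an orthonormal basis of its range, yields
\[
 \E\bigl(\|P\xi\|^2+e^{-2L}\|\xi\|^2\bigr)\le\frac{2N}q+e^{-L}\le3Ne^{-L}.
\]
There are at most $N$ targets. By Markov's inequality, with probability at least $1-1/(10n)$ all of them satisfy
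\[
 \|P\xi\|^2+e^{-2L}\|\xi\|^2\le\omega^2:=30nN^2e^{-L}.
\]
On this event, $\|K\xi\|\le\omega$ and $e^{-L}\|v\|\le e^{-L}+\omega$. Since $\|K\|\le1$,
\[
 \|Kv-\psi\|\le\|(XX^*\otimes I)\psi-\psi\|+\|K\psi-\psi\|+\|K\xi\|\le\err(S)+e^{-L}+\omega .
\]
Together with \eqref{eq:Kv}, we obtain $\err(S^+)\le\err(S)+3e^{-L}+3\omega\le\err(S)+e^{-L/3}$.
\end{proof}

It remains to see that step 1 finds an admissible shift.

\begin{lemma}\label{lem:shift}
If $\err(S)\le1/n$, then $\sigma'$ is admissible.
\end{lemma}

\begin{proof}
This is clear for $c=0$. Otherwise, \eqref{eq:lambda} gives $\langle\psi_0,(H-H_c)\psi_0\rangle\ge E_0-\lambda_c-1$, so that $\langle\psi_0,H_c\psi_0\rangle\le\lambda_c+1$. Applying \eqref{eq:rayleigh} to $\psi_0$ and $S\otimes\cH_{>c}$, we get $\lambda_c\le\mu\le\lambda_c+2$.
\end{proof}

\subsection{Local rank bounds}\label{sec:ranks}

We first bound the best approximation ranks of the targets. The argument does not involve thresholding.

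\begin{lemma}\label{lem:targets}
At every cut, each target is within $e^{-L/4}$ of a vector of rank at most $e^{3L}$.
\end{lemma}

\begin{proof}
Perform the sweep with $\sigma'=\lambda_c$, with exact products $\tilde w=w$, and with $S^+$ as the next subspace. By Proposition~\ref{prop:local}, with positive probability all subspaces have dimension at most $e^Lq$ and error at most $ne^{-L/3}\le e^{-L/4}$. This covers the cuts that are multiples of $\ell$. For the others, tensor the preceding subspace with fewer than $\ell$ sites, and note that $e^Lqd^\ell\le e^{3L}$.
\end{proof}

The next lemma adapts the trimming argument of \cite{LVV,ALVV} to soft thresholding.

\begin{lemma}\label{lem:trim}
Let $\dim S^+\le e^Lq$. The subspace $S^{\rm new}$ produced in step 5 has ranks at most $2e^{16L}$. It satisfies $\dim S^{\rm new}\le\dim S^+$ and
\[
 \err(S^{\rm new})\le\err(S^+)+e^{-L/3}.
\]
\end{lemma}

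\begin{proof}
The squared Frobenius norm of $X^+$ is at most $2e^{2L}$, and thresholding does not increase it. So at each cut, at most $2e^{2L}/\alpha^2=2e^{16L}$ singular values survive. The number of columns is unchanged.

Let $\psi$ be a target, and let $\tau$ be the norm of its projection onto $S^+\otimes\cH_{>c+\ell}$. Choose a unit vector $y$ with $\langle\psi,(X^+\otimes I)y\rangle=\tau$. Let $X^{(i)}$ be the tensor obtained after thresholding at the first $i$ cuts, and put $v_i=(X^{(i)}\otimes I)y$. By \eqref{eq:F}, $v_i=F_iv_{i-1}$ with $0\le F_i\le I$. Hence $\|v_i\|\le1$ and $\|v_{i-1}-v_i\|\le1$.

At the cut $i$, the tensor $X^{(i-1)}-X^{(i)}$ has spectral norm at most $\alpha$. Contraction with $y$ multiplies this matrix from the right by a matrix of spectral norm at most one. So $v_{i-1}-v_i$ also has spectral norm at most $\alpha$ at the cut $i$.

By Lemma~\ref{lem:targets} with $4L$ in place of $L$, the truncated singular value decomposition of $\psi$ at this cut, with at most $e^{12L}$ terms, has error at most $e^{-L}$. Its nuclear norm is at most $e^{6L}$. Therefore
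\[
 |\langle\psi,v_{i-1}-v_i\rangle|\le\alpha e^{6L}+e^{-L}=2e^{-L}.
\]
The last $v_i$ lies in $S^{\rm new}\otimes\cH_{>c+\ell}$, so the projection of $\psi$ onto this space has norm at least $\tau-2ne^{-L}$. The squared distance thus grows by at most $4ne^{-L}\le e^{-2L/3}$.
\end{proof}

We now turn to step 3, where the accuracy is far smaller than any fixed power of $e^{-L}$.

\begin{lemma}\label{lem:words}
There is a constant $C_2$ such that the following holds with $r=\lceil e^{C_2L}\rceil$. If $\sigma'$ is admissible and $S$ has ranks at most $2e^{16L}$, then step 3 yields $\|\tilde wx-wx\|\le e^{-4k\ell}$. All its iterates satisfy the rank bound of Lemma~\ref{lem:thresh}, which is $e^{O(L)}$.
\end{lemma}

\begin{proof}
A word $w\in\cW_j$ has $t\le2T/\delta+k\le9nL$ factors, each of norm at most one. Each of its partial products is an operator $\Omega$ as in Corollary~\ref{cor:rank}, with
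\[
 (m,\delta,T,k,\sigma)\quad\text{replaced by}\quad(j,2\delta,4T,10k,\sigma').
\]
At every cut, it is therefore within $e^{-5k\ell}=\zeta$ of an operator of Kronecker rank at most
\[
 \ell d^{2\ell}\bigl(10k\ell\log(2T/\delta)\bigr)^{10Ck}\le e^{CL},
\]
where we used Lemma~\ref{lem:param}. The unit vector $x$ has ranks at most $2e^{16L}$. So the hypothesis of Lemma~\ref{lem:thresh} holds with $r=\lceil e^{C_2L}\rceil$ for a suitable $C_2$. The error is at most $2tn\zeta\le e^{-4k\ell}$.
\end{proof}

\subsection{Global bounds}

\begin{theorem}\label{thm:main}
Let $H$ be of the form \eqref{eq:H}, let $0<\eta\le1$ and $N$ satisfy \eqref{eq:N}, and let $0<\eps<1$. Algorithm~1 uses at most
\[
 \exp\bigl(C\eta^{-1}\log^2(2/\eta)\bigr)\,(nN/\eps)^C
\]
operations, where $C$ depends only on $d$ and $\vartheta$. With probability at least $9/10$, it returns orthonormal tensor trains $\phi_i$ and values $\mu_i=\langle\phi_i,H\phi_i\rangle$ such that
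\[
 E_i\le\mu_i\le E_i+\eps\qquad\text{for all }i\text{ with }E_i\le E_0+\vartheta\eta .
\]
\end{theorem}

\begin{proof}
We show by induction that, after $b$ passes through the loop and with probability at least $1-b/(10n)$, the run has not failed and
\[
 \dim S\le e^Lq,\qquad S\text{ has ranks at most }2e^{16L},\qquad\err(S)\le2be^{-L/3}.
\]
This is clear for $b=0$. Suppose it holds for some $b$, and that another pass is made. Since $b\le n$, we have $\err(S)\le e^{-L/4}\le1/n$, so the shift is admissible by Lemma~\ref{lem:shift}. Lemma~\ref{lem:words} then provides the hypothesis of Proposition~\ref{prop:local}. That proposition and Lemma~\ref{lem:trim} give the claim for $b+1$.

With probability at least $9/10$, the final space $V=S\otimes\cH_{>c}$ is thus within $e^{-L/4}$ of every target. Let $\psi_i$ be a target. Every unit vector in the span of $\psi_0,\dots,\psi_i$ is within $\sqrt Ne^{-L/4}\le\eps/n$ of $V$. The projection onto $V$ is therefore injective on this span. By \eqref{eq:rayleigh}, the Rayleigh quotient on its image is at most $E_i+\eps$. The min-max principle gives $E_i\le\mu_i\le E_i+\eps$.

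As for the cost, there are at most $n$ passes. Each involves $e^{O(L)}$ vectors and words, with at most $9nL$ factors per word. All ranks in step 3 are $e^{O(L)}$ by the stopping rule, and hence so are the ranks of $S^+$. Finally, $\dim V\le e^Lqd^\ell$. The total is $e^{O(L)}$ operations, which is the stated bound.
\end{proof}

\begin{remark}
The vectors converge as well. Let $\psi_i$ be a target with $\gamma=E_{i+1}-E_i>0$. Let $P_\psi$ and $P_\phi$ be the projections onto the spans of the first $i+1$ exact and computed vectors. Then $\gamma\tr(P_\phi(I-P_\psi))\le\tr(HP_\phi)-\tr(HP_\psi)\le N\eps$. So $\|P_\phi-P_\psi\|^2\le2N\eps/\gamma$, and an inverse polynomial spacing costs only a polynomial factor.
\end{remark}

\begin{cor}[Low density of states]
Let $\eta>0$ be constant, and let \eqref{eq:N} hold with $N$ polynomial in $n$. Then the eigenvalues in $[E_0,E_0+\vartheta\eta]$ and associated states are computed as in Theorem~\ref{thm:main} with a number of operations polynomial in $n$ and $1/\eps$. This remains true for $\eta$ of order $(\log\log n)^2/\log n$.
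\end{cor}

\begin{proof}
For $\eta\le1$ this is Theorem~\ref{thm:main}. For $\eta>1$, apply it to $H/\eta$.
\end{proof}

\begin{cor}[Critical chains]
Let $\beta\ge1$ and $Z\ge\tr e^{-\beta(H-E_0)}$ be given. With probability at least $9/10$, a tensor train of energy at most $E_0+\eps$ is found in
\[
 \exp\bigl(C\sqrt\beta\,\log^2(2\beta)\bigr)\,(nZ/\eps)^C
\]
operations. In particular, let $z>0$, and suppose that $\log Z=O(n\beta^{-1/z})$ at $\beta=n^{2z/(z+2)}$. Then the cost is $\exp(O(n^{z/(z+2)}\log^2n))\,\eps^{-C}$.
\end{cor}

\begin{proof}
Condition \eqref{eq:N} holds with $N=\lceil e^{\beta\eta}Z\rceil$. Take $\eta=\beta^{-1/2}$. For the stated value of $\beta$, we have $n\beta^{-1/z}=\sqrt\beta=n^{z/(z+2)}$.
\end{proof}

The hypothesis on $Z$ is the scaling expected at a critical point with dynamical exponent $z$. The conformal case is $z=1$. We assume it at one temperature and do not verify it for specific models.

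\section{Adaptation to arbitrary densities of states}\label{sec:general}

When $N$ is exponentially large, sampling is of no use. We can instead take $L$ proportional to $n$ and apply the filter once to the whole chain. The relevant accuracy is then exponentially small, but Lemma~\ref{lem:thresh} keeps the ranks subexponential.

\begin{theorem}
Let $H$ be of the form \eqref{eq:H} with $n\ge3$, and let $1/n\le\eta\le1$. A number in $[E_0,E_0+\eta]$ can be computed deterministically in $\exp(Cn^{2/3}\eta^{-1/3}\log n)$ operations.
\end{theorem}

\begin{proof}
Replace each site by $\C^d\otimes\C^d$, with $H$ acting on the first factors. Let $x$ be the product of the maximally entangled unit vectors of the sites. It has ranks one, and its projection onto the ground space has norm at least $d^{-n/2}$. Put
\[
 L=C_3n,\qquad\ell=\max\{3,\lceil(n^2/\eta)^{1/3}\rceil\}\le n,
\]
with a large constant $C_3$. Take $\delta$ and $T$ from Lemma~\ref{lem:filter} with $\vartheta=1/2$ and window $\eta/2$, and let $k=\lceil(16+2d^4)T\rceil$. Then $1\le T\le C\ell$ and $k\ell\ge24L$.

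For each multiple $\sigma\in[0,n]$ of $\eta/4$, approximate the vectors $B_n(\delta,\sigma)^ax$, $a\le T/\delta$, by \eqref{eq:iteration}. Use $\zeta=e^{-k\ell/2}$ and the rank $r=n^{O(\ell)}$ from Corollary~\ref{cor:rank}. Discard $\sigma$ if the rank bound of Lemma~\ref{lem:thresh} is exceeded. Otherwise, compute the least Ritz value of $H$ in the span of the iterates. Return the smallest value found. It is at least $E_0$, and the cost is $n^{O(\ell)}$.

One of the shifts satisfies $E_0-\eta/4\le\sigma\le E_0$. For this shift, Corollary~\ref{cor:rank} and Lemma~\ref{lem:thresh} apply. With the filter $K$ of Lemma~\ref{lem:filter}, the distance of $Kx$ from the span of the iterates is at most
\[
 e^{4T\ell}\cdot8n^2T\,e^{-k\ell/2}\le8n^2Te^{-8L}\le e^{-L}.
\]
Moreover, $\|Kx\|\ge d^{-n/2}/2$, and the Rayleigh quotient of $Kx$ is at most $E_0+\eta/2+4nd^ne^{-2L}$. By \eqref{eq:rayleigh}, the least Ritz value exceeds this by at most $2nd^{n/2}e^{-L}$. For large $C_3$, it is therefore at most $E_0+\eta$.
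\end{proof}

\section{Conclusion}

The low-energy spectrum of a spin chain can be computed at a cost polynomial in the number of states in a window of fixed width. The gap assumption is removed by using random projections without bias. The cost stays polynomial because thresholded iterates follow the best approximation ranks down to superpolynomially small errors.

The exponents obtained here are large, and we do not propose Algorithm~1 for practical use. It would be of interest to know whether the sampling step can be made deterministic, and whether the exponent $1/3$ for conformal chains can be lowered. A further question is whether hypotheses on all subchains, rather than on $H$ alone, lead to a polynomial bound at criticality.

\begin{thebibliography}{99}

\bibitem{Affleck} I.~Affleck, Universal term in the free energy at a critical point and the conformal anomaly, \emph{Phys. Rev. Lett.} 56 (1986), 746--748.

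\bibitem{AGIK} D.~Aharonov, D.~Gottesman, S.~Irani, J.~Kempe, The power of quantum systems on a line, \emph{Comm. Math. Phys.} 287 (2009), 41--65.

\bibitem{AKLV} I.~Arad, A.~Kitaev, Z.~Landau, U.~Vazirani, An area law and sub-exponential algorithm for 1D systems, arXiv:1301.1162.

\bibitem{ALVV} I.~Arad, Z.~Landau, U.~Vazirani, T.~Vidick, Rigorous RG algorithms and area laws for low energy eigenstates in 1D, \emph{Comm. Math. Phys.} 356 (2017), 65--105.

\bibitem{BDS} M.~Bachmayr, M.~Dolbeault, P.~Sachsenmaier, Iterative thresholding low-rank time integration, arXiv:2507.15848.

\bibitem{BS} M.~Bachmayr, R.~Schneider, Iterative methods based on soft thresholding of hierarchical tensors, \emph{Found. Comput. Math.} 17 (2017), 1037--1083.

\bibitem{CWZ} S.~L.~Chandra, D.~Wang, C.~Zhang, Ground state energy estimation and preparation by the truncated power method, arXiv:2610.05627.

\bibitem{CF} C.~T.~Chubb, S.~T.~Flammia, Computing the degenerate ground space of gapped spin chains in polynomial time, arXiv:1502.06967.

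\bibitem{DL} R.~A.~DeVore, G.~G.~Lorentz, \emph{Constructive Approximation}, Springer, 1993.

\bibitem{Hastings} M.~B.~Hastings, Entropy and entanglement in quantum ground states, \emph{Phys. Rev. B} 76 (2007), 035114.

\bibitem{Huang} Y.~Huang, A polynomial-time algorithm for the ground state of one-dimensional gapped Hamiltonians, arXiv:1406.6355.

\bibitem{Hutchinson} M.~F.~Hutchinson, A stochastic estimator of the trace of the influence matrix for Laplacian smoothing splines, \emph{Comm. Statist. Simulation Comput.} 19 (1990), 433--450.

\bibitem{Kim} D.~Kim et al., Spectral small-incremental-entangling: breaking quasi-polynomial complexity barriers in long-range interacting systems, arXiv:2509.12014.

\bibitem{KAA} T.~Kuwahara, \'A.~M.~Alhambra, A.~Anshu, Improved thermal area law and quasilinear time algorithm for quantum Gibbs states, \emph{Phys. Rev. X} 11 (2021), 011047.

\bibitem{LVV} Z.~Landau, U.~Vazirani, T.~Vidick, A polynomial time algorithm for the ground state of one-dimensional gapped local Hamiltonians, \emph{Nature Phys.} 11 (2015), 566--569.

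\bibitem{LW} L.-H.~Lim, J.~Weare, Fast randomized iteration: diffusion Monte Carlo through the lens of numerical linear algebra, \emph{SIAM Rev.} 59 (2017), 547--587.

\bibitem{Masanes} Ll.~Masanes, Area law for the entropy of low-energy states, \emph{Phys. Rev. A} 80 (2009), 052104.

\bibitem{Oseledets} I.~V.~Oseledets, Tensor-train decomposition, \emph{SIAM J. Sci. Comput.} 33 (2011), 2295--2317.

\bibitem{SCV} N.~Schuch, J.~I.~Cirac, F.~Verstraete, Computational difficulty of finding matrix product ground states, \emph{Phys. Rev. Lett.} 100 (2008), 250501.

\bibitem{White} S.~R.~White, Density matrix formulation for quantum renormalization groups, \emph{Phys. Rev. Lett.} 69 (1992), 2863--2866.

\end{thebibliography}

\section{Appendix}

We use two classical facts from approximation theory \cite{DL}. By Jackson's theorem, an even $\pi$-periodic function with Lipschitz constant $M$ is uniformly within $CM/p$ of a polynomial of degree $p$ in $\cos^2\theta$. By A.~Markov's inequality, a polynomial $f$ of degree $p$ on an interval of length $b$ satisfies $\|f'\|_\infty\le2p^2b^{-1}\|f\|_\infty$.

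\begin{proof}[Proof of Lemma~\ref{lem:filter}]
Let $u=\lceil4n/\ell\rceil$, so that $1/\ell\le u\delta\le5/(4\ell)$. The eigenvalue of $B_n(\delta,\sigma)^u$ at the energy $\sigma+x$ is $y(x)=(1-\delta x)^u\in[0,1]$, which decreases in $x$. We have
\[
 1-y(\eta)\le\frac{5\eta}{4\ell}\le\frac12,\qquad y(\vartheta\eta)-y(\eta)\ge(1-\vartheta)\eta\,u\delta\,y(\eta)\ge\frac{(1-\vartheta)\eta}{2\ell}.
\]
Write $y(\vartheta\eta)=\cos^2\theta_0$ and $y(\eta)=\cos^2\theta_1$, with $0\le\theta_0<\theta_1\le\pi/2$. Then
\[
 \theta_1-\theta_0\ge\sin\theta_1-\sin\theta_0\ge\frac{\sin^2\theta_1-\sin^2\theta_0}{2\sin\theta_1}\ge\frac{1-\vartheta}5\sqrt{\eta/\ell}.
\]
Apply Jackson's theorem, with error $1/6$, to the even $\pi$-periodic function equal to $5/6$ on $[0,\theta_0]$, equal to $1/6$ on $[\theta_1,\pi/2]$, and linear in between. This gives a polynomial $f\colon[0,1]\to[0,1]$ of degree at most $C\sqrt{\ell/\eta}$, with $f\ge2/3$ on $[y(\vartheta\eta),1]$ and $f\le1/3$ on $[0,y(\eta)]$.

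Let $g(y)$ be the probability that more than half of $\lceil18L\rceil$ independent trials succeed, each with probability $f(y)$. This is a polynomial with values in $[0,1]$ on $[0,1]$, of degree $p\le CL\sqrt{\ell/\eta}$. By Hoeffding's inequality, $g\ge1-e^{-L}$ on the first interval and $g\le e^{-L}$ on the second. We take $K=g(B_n(\delta,\sigma)^u)$.

For large $C_0$ we have $pu\delta\le T$, and hence $p\le T\ell$. The coefficients of $g$ in the Chebyshev basis of $[0,1]$ are at most $2$ in modulus. The $i$th basis polynomial has monomial coefficients of alternating sign, so their absolute sum is the modulus of its value at $-1$, which is at most $6^i$. Thus $\sum|\kappa_a|\le2\sum_{i\le p}6^i\le e^{4p}\le e^{4T\ell}$.
\end{proof}

\begin{lemma}[Sparse exponents]\label{lem:nodes}
For all integers $a\ge0$ and $p\ge1$, there are real coefficients $\gamma_t$, indexed by the $t\in\cT_p$ with $t\le2a$, such that
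\[
 \sum_t|\gamma_t|\le2,\qquad\sup_{0\le x\le1}\Bigl|x^a-\sum_t\gamma_tx^t\Bigr|\le2\cdot3^{-p}.
\]
\end{lemma}

\begin{proof}
If $a\le4p^2$, then $a\in\cT_p$ and there is nothing to prove. Otherwise $a\in[b,2b]$ with $b=2p^22^v$ for some integer $v\ge0$. The nodes $u2^v$ with $2p^2\le u\le4p^2$ belong to $\cT_p$ and are at most $2a$. Every point of $[b,2b]$ is within $b/(4p^2)$ of one of them. By Markov's inequality, the maximum modulus on $[b,2b]$ of a polynomial of degree $p$ is at most twice its maximum modulus at the nodes. By duality, there are $\gamma_t$ with $\sum|\gamma_t|\le2$ such that $f(a)=\sum\gamma_tf(t)$ for all such polynomials $f$.

For $0<x\le1$, the function $t\mapsto x^t$ is entire and bounded by one for $\operatorname{Re}t\ge0$. By Cauchy's estimates, its Taylor polynomial of degree $p$ at $3b/2$ has error at most $\sum_{i>p}3^{-i}=3^{-p}/2$ on $[b,2b]$. The claim follows, and the case $x=0$ is trivial.
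\end{proof}

\begin{lemma}[Sampling noise]\label{lem:variance}
Let $X\colon\C^p\to\cH_c$ be an isometry, and let $R$ be a $p\times q$ matrix with independent entries $\pm q^{-1/2}$ of uniform sign. For unit vectors $\psi,\phi\in\cH_n$, the vector $\xi=(X(RR^{\mathsf T}-I)X^*\otimes I)\psi$ satisfies
\[
 \E\|\xi\|^2\le p/q,\qquad\E|\langle\phi,\xi\rangle|^2\le2/q .
\]
\end{lemma}

\begin{proof}
The symmetric matrix $M=RR^{\mathsf T}-I$ has zero diagonal. Its entries $M_{ab}$ with $a<b$ are uncorrelated, with mean zero and variance $1/q$. Thus $\E M^2=\frac{p-1}qI$, which gives the first bound.

Let $\psi^{(a)},\phi^{(a)}\in\cH_{>c}$ be the contractions of $\psi,\phi$ with the $a$th column of $X$. Then $\langle\phi,\xi\rangle=\sum_{a\ne b}M_{ab}\langle\phi^{(a)},\psi^{(b)}\rangle$, and so
\[
 \E|\langle\phi,\xi\rangle|^2=\frac1q\sum_{a<b}\bigl|\langle\phi^{(a)},\psi^{(b)}\rangle+\langle\phi^{(b)},\psi^{(a)}\rangle\bigr|^2\le\frac2q\sum_{a,b}\|\phi^{(a)}\|^2\|\psi^{(b)}\|^2\le\frac2q .\qedhere
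\]
\end{proof}

\end{document}
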